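\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Summable cuts and the ergodicity of dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that dispersing billiards are ergodic in every dimension. The scatterers need only be convex and $C^3$, with positive curvature almost everywhere. Corners, infinite horizon, and orbits with $0$ Lyapunov exponents are allowed. In dimension $\geq3$, ergodicity was known for algebraic scatterers, or under an assumption on the growth of complexity. More generally, we prove the local ergodic theorem of Sinai and Chernov for semi-dispersing billiards with no algebraicity assumption.

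The probabilities that a stable leaf is cut form a summable series, however slowly the leaf contracts. We show that this forces every invariant set to have finite perimeter, and that almost every point on the boundary of such a set has a half-orbit which is not summable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hopf's argument is the main tool for proving that a volume preserving system with some hyperbolicity is ergodic. It needs three inputs: stable and unstable leaves, their absolute continuity, and enough long leaves to connect nearby points. When the Lyapunov exponents do not vanish, the first two are supplied by Pesin theory \cite{Pesin}, which Katok and Strelcyn extended to maps with singularities \cite{KS}. Ben Ovadia \cite{BO} showed that for these two inputs, exponential contraction can be traded for a summability condition along the orbit, together with a temperability condition. The first two inputs alone do not give ergodicity. This paper is about the third one, and about the role which summability plays in it.

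The classical setting for this problem is that of billiards with convex scatterers. There the leaves never expand in the relevant time direction, but they may contract arbitrarily slowly, and singularities cut them into arbitrarily small pieces. Sinai proved that planar dispersing billiards are ergodic \cite{Sinai}. Sinai and Chernov \cite{SC} formulated a local ergodic theorem for semi-dispersing billiards in all dimensions, which was developed further in \cite{KSS,LW}. It underlies the proof of the Boltzmann-Sinai hypothesis on the torus, completed in \cite{Simanyi}.

The proofs of that theorem rely on the regularity of the iterated singularity sets. B\'alint, Chernov, Sz\'asz and T\'oth discovered that this regularity fails in dimension $\geq3$, and they repaired the proof for algebraic scatterers \cite{BCST}. For other scatterers even the periodic Lorentz gas was left without a proof of ergodicity. B\'alint, Bachurin and T\'oth \cite{BBT} gave a proof for dispersing billiards with finite horizon and no corners, assuming that the complexity of the singularities grows sub-exponentially. That assumption can fail \cite{BT}. To our knowledge the general case has remained open; see \cite{Szasz} for a survey.

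We settle it by not studying the geometry of the iterated singularities at all. A summation over returns shows that the points whose leaves are shorter than $\epsilon$ have measure $O(\epsilon)$. The classical proofs need to improve this to $o(\epsilon)$, after discarding finitely many singularity sets. Our observation is that $O(\epsilon)$ already says that every invariant set has {\em finite perimeter}. De Giorgi's structure theorem then provides the missing regularity. It provides it for the boundary of the invariant set, which is the only place where it is needed. This is reminiscent of the use of bounded variation for expanding maps \cite{LY}, although no transfer operator appears here.

Two neighboring problems, ergodicity for irrational triangles \cite{OAI} and for nonpositively curved surfaces \cite{RHRHW}, were solved recently. We do not use those works.

\subsection{Main results}
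Let $d\geq2$, and let $\mathbb{T}^d=\R^d/\mathcal{L}$ be a flat torus. A {\em scatterer} is a closed convex proper subset of $\R^d$ with non-empty interior and $C^3$ boundary. Fix a non-empty, locally finite, $\mathcal{L}$-invariant family of scatterers, and let $Q$ be a connected component of the complement of their union in $\mathbb{T}^d$. Throughout the paper we assume that the scatterers which pass through any given point of $\partial Q$ have linearly independent normals there.

A point of $\partial Q$ is {\em smooth} if it lies on a single scatterer, and a {\em corner} otherwise. A smooth point is {\em dispersing} if the second fundamental form there is positive definite. The billiard flow $g_t$ acts on $M:=Q\times S^{d-1}$ by free motion and specular reflection, and preserves the Liouville measure $\mu$.

\begin{theorem}\label{main}
If almost every point of $\partial Q$ is dispersing, then $(M,g_t,\mu)$ is ergodic.
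\end{theorem}

\noindent\textbf{Remark:} By known results, the flow is then Bernoulli (see \cite{SC,CH,OW}). We do not reprove this.

\medskip
A trajectory segment is {\em regular} if all of its collisions are transversal and take place at smooth points. The infinitesimal perturbations of such a segment are described by Jacobi fields $J$ orthogonal to the velocity (see \S\ref{jacobi}). A regular segment with endpoints in $Q$ is {\em sufficient} if no $J\neq0$ has $J'\equiv0$ on it. One collision at a dispersing point makes a segment sufficient. Set
$$\cO:=\{p\in M:\text{for some }T>0\text{, the trajectory of }p\text{ is regular and sufficient on }[-T,0]\}.$$
This is an open set. The {\em singular rays} are the elements of the following two manifolds of dimension $2d-3$:
\begin{enumerate}
\item $\cS_1$, the unit vectors tangent to $\partial Q$ at smooth points, excluding scatterers which are bounded by hyperplanes;
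\item $\cS_2$, the unit vectors pointing strictly into $Q$ from points which lie on exactly two scatterers.
\end{enumerate}
The following condition is due to Sinai and Chernov.

\begin{definition}
The {\em Ansatz} holds if for almost every element of $\cS_1$ and of $\cS_2$ there is $T>0$ such that its trajectory is regular and sufficient on $[s,T]$ for all small $s>0$.
\end{definition}

\begin{theorem}\label{local}
If the Ansatz holds, then every point of $\cO$ has a neighborhood which is contained, modulo a null set, in one ergodic component.
\end{theorem}

Our last theorem does not assume the Ansatz. In analogy with \cite{BO}, call a regular half-trajectory {\em summable} if every bounded Jacobi field along it is square integrable. Call it {\em contracting} if every bounded Jacobi field along it tends to $0$. The norms of these fields are monotone, so summable half-trajectories are contracting.

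\begin{theorem}\label{perimeter}
Every point of $\cO$ lies on a local cross-section $U$ with the following property. For every invariant measurable set $A$, the set $A\cap U$ has finite perimeter in $U$. Moreover, $\cH^{2d-3}$-almost every point of its reduced boundary has a regular half-trajectory which is not contracting, and in particular not summable.
\end{theorem}

\subsection{Overview of the proof}
The proof in \cite{SC,KSS,LW} consists of:
\begin{enumerate}
\item A tail bound: the leaves of size $\epsilon$ which are cut after a long time have measure $\ll\epsilon$.
\item A geometric analysis of the singularities which cut leaves within a bounded time.
\item A covering by small boxes, and a connectivity argument for the boxes which have many long leaves.
\end{enumerate}
The second step is the one which breaks down in high dimension. We keep the first, and replace the other two.
\begin{enumerate}
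\item A cut leaf forces its orbit to pass close to a corner or to a tangency, and these events are summable over the returns to a section. This is the content of \S\ref{cuts}. The summation over returns, and the way in which the Ansatz is used, go back to \cite{SC}.
\item Invariant sets have finite perimeter. This is the content of \S\ref{bv}.
\item At almost every point of the reduced boundary, the normal singles out a time direction in which the orbit is regular. The leaves of that direction cross the boundary, and so they have to be cut. This contradicts the tail bound. This is the content of \S\ref{boundary}.
\end{enumerate}
In \S\ref{global} we deduce Theorem \ref{main}. Besides standard geometric measure theory, we quote two results: the theory of Katok and Strelcyn (Theorem \ref{ks}), and the theorem of \cite{BFK} that every point of $\overline{Q}$ has a neighborhood in which the number of collisions of a trajectory segment is uniformly bounded. By the latter, a half-trajectory which is not regular has a {\em first singular time}, at which it meets a corner or is tangent to a scatterer.

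\subsection{Notation}
\begin{enumerate}
\item $n:=d-1$, and $\cH^k$ is the $k$-dimensional Hausdorff measure.
\item $\gamma_p(t)$ is the position of $g_tp$. Nearby trajectories are compared in the cover $\R^d$.
\item $\rho_K$ is the distance to the scatterer $K$.
\item $C$ and $c$ are positive constants which may change from line to line, and do not depend on $\epsilon,\eta,\delta,\kappa$ or $k$.
\item The measure of a set which is not known to be measurable means its outer measure.
\end{enumerate}

\section{Linearization- Jacobi fields and leaves}

\subsection{Jacobi fields}\label{jacobi}
Let $(\gamma_s)$ be a $C^1$ family of regular trajectories. After shifting the time origin of each $\gamma_s$, the field $J=\partial_s\gamma_s$ is orthogonal to the velocity at one time, and hence at all times. We always use this synchronization. Identify the spaces $\dot\gamma(t)^\perp$ by translation along flights, and by reflection at collisions. Then $J$ is continuous, $J''=0$ along flights, and at a collision
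$$J'(t^+)=J'(t^-)+\mathsf{K}J(t).$$
Here $\mathsf{K}$ is symmetric and non-negative, and it is positive definite at a dispersing point (see \cite{SC}). The symplectic form $\omega(J,I):=\langle J,I'\rangle-\langle J',I\rangle$ does not depend on $t$. The equations also show that {\em $|J|$ is a convex function of $t$}.

\begin{lemma}\label{green}
Let $p\in M$ have a regular future. The Jacobi fields which are bounded on $[0,\infty)$ form a Lagrangian subspace $E^s(p)$, and their norms are non-increasing. If there is no collision in $[0,\tau]$, then
$$E^s(p)=\{J:J'(0)=-BJ(0)\},\qquad B=B^t,\quad 0\leq B\leq\tau^{-1}.$$
The map $E^s$ is continuous on the set of points with a regular future.
\end{lemma}
\begin{proof}
For $T>\tau$, the fields with $J(T)=0$ form a Lagrangian subspace, and by convexity their norms do not increase on $[0,T]$. So this subspace has the form $J'(0)=-B_TJ(0)$ with $B_T$ symmetric. Since $|(1-tB_T)J(0)|$ does not increase on $[0,\tau]$, we have $0\leq B_T\leq\tau^{-1}$. A limit point $B$ of $B_T$ gives an $n$-dimensional space of fields with non-increasing norms. A bounded field with $J(0)=0$ vanishes by convexity, so there are no other bounded fields. Finally, if $p_j\to p$, then any limit of fields in $E^s(p_j)$ has non-increasing norm on every interval $[0,T]$, and so it lies in $E^s(p)$.
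\end{proof}

The space $E^u(p)$ is defined in the same way for points with a regular past.

\begin{lemma}\label{window}
For every compact $\cW\subset\cO$ there exist $T_1>0$ and $\theta_1<1$ such that, if $q\in\cW$ and $\gamma_q$ is regular on $[-T_1,0]$, then every Jacobi field along $\gamma_q$ satisfies
$$\min_{[-T_1,0]}|J|\leq\theta_1\max_{[-T_1,0]}|J|.$$
\end{lemma}
\begin{proof}
Let $q_0\in\cW$ be sufficient on $[-T,0]$. Along flights $(|J|^2)''=2|J'|^2$, so no $J\neq0$ has constant norm on $[-T,0]$. The ratio $\min|J|/\max|J|$ over $[-T,0]$ is a continuous function of $q$ near $q_0$ and of the line spanned by $J$. So it is bounded away from $1$ near $q_0$. The ratio does not increase when the interval is enlarged. Take a finite subcover of $\cW$.
\end{proof}

\subsection{A cross-section}\label{section}
From now until the end of \S\ref{boundary}, fix $p_0=(x_0,v_0)\in\cO$, and fix $\tau>0$ so that the ball of radius $4\tau$ around $x_0$ is embedded in $Q$. Give the states $(x,v)$ near $p_0$ with $x-x_0\perp v_0$ the coordinates $(y,\xi)\in v_0^\perp\times v_0^\perp=\R^{2n}$, where $y=x-x_0$ and $\xi$ is the projection of $v$ to $v_0^\perp$. Let $U\Subset U'$ be small concentric open cubes around $p_0$ in these coordinates, with $\overline{U'}\subset\cO$. Let $m$ be the Lebesgue measure $dy\,d\xi$, so that $\mu=m\times dt$ near the section.

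For almost every $p\in U$, let $0=t_0<t_1<t_2<\cdots$ be the times of its visits to $U$. Then $t_{k+1}-t_k\geq2\tau$. The return map preserves $m$, and the first excursions from $U$ are disjoint. Therefore, for every measurable $f\geq0$ on $M$ and every $k$,
\begin{equation}\label{kac}
m(D_k(f))\leq\int f\,d\mu,\qquad\text{where }D_k(f):=\Big\{p\in U:\int_{t_k}^{t_{k+1}}f(g_tp)\,dt\geq1\Big\}.
\end{equation}

A tangent vector $(\delta y,\delta\xi)$ at a point of $U'$ corresponds to the Jacobi field with $J(0)=\delta y-\langle\delta y,v\rangle v$ and $J'(0)=\delta v$. Under this identification $\omega$ is the standard symplectic form, and $\langle J(0),J'(0)\rangle=\langle\delta y,\delta\xi\rangle$. For $J\in E^u$, Lemma \ref{window} and convexity give $\langle J(0),J'(0)\rangle\geq\frac{1-\theta_1}{T_1}|J(0)|^2$. So wherever they are defined on $U'$, the spaces $E^s$ and $E^u$ are the graphs $\delta\xi=S^s\delta y$ and $\delta\xi=S^u\delta y$ of symmetric matrices with
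\begin{equation}\label{slopes}
-\tau^{-1}\leq S^s\leq0,\qquad c_0\leq S^u\leq\tau^{-1},
\end{equation}
for a constant $c_0>0$.

\begin{lemma}\label{meet}
Let $\phi^s,\phi^u$ be $C^1$ maps on the closed ball $\overline{B}(y_1,R)$, whose derivatives satisfy the respective bounds in \eqref{slopes}. If $|\phi^u(y_1)-\phi^s(y_1)|\leq c_0R$, then their graphs intersect.
\end{lemma}
\begin{proof}
Let $F:=\phi^u-\phi^s$. On the boundary of the ball, $\langle F(y),y-y_1\rangle\geq c_0R^2-|F(y_1)|R\geq0$. By Brouwer's theorem $F$ has a zero.
\end{proof}

\subsection{Leaves and their absolute continuity}
Almost every $p\in U$ returns to $U$ with positive frequency. By Lemma \ref{window}, the fields in $E^s(p)$ then decay exponentially in the future, and those in $E^u(p)$ decay exponentially in the past. So the $2n$ Lyapunov exponents transverse to the flow are non-zero almost everywhere on $U$, and the following theorem applies.

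\begin{theorem}[{\cite[Parts I and II]{KS}}]\label{ks}
Through almost every $p\in U$ there passes an injectively immersed $C^1$ manifold $W^s(p)\subset U'$ of dimension $n$, possibly disconnected, with the following properties.
\begin{enumerate}
\item Every $z\in W^s(p)$ has a regular future, has the same forward Birkhoff averages of continuous functions as $p$, and satisfies $T_zW^s(p)=E^s(z)$. The manifold contains a disc around $p$ whose size is a positive measurable function of $p$.
\item $W^s(p)$ is the same for all visits of $p$ to $U$. If two points of $U'$ are joined by a regular segment and one of them lies in $W^s(p)$, then so does the other, and the transition map between them is a local diffeomorphism of $W^s(p)$.
\item If $m(Z)=0$, then $Z\cap W^s(p)$ is null in $W^s(p)$ for almost every $p$.
\item If $Z$ is a null subset of an $n$-dimensional $C^1$ disc, then the set of $p$ for which $W^s(p)$ meets the disc transversally at a point of $Z$ is $m$-null.
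\end{enumerate}
The symmetric statement holds for $W^u(p)$.
\end{theorem}

\noindent\textbf{Remark:} This is the form in which \cite{KS} is used in \cite{SC,KSS,BCST}, and it is not affected by the difficulty found in \cite{BCST}. Its hypotheses concern a single iterate of the collision map, after transparent walls are added to bound the flights. The $\epsilon$-neighborhood of the states whose flight begins or ends at a corner or a tangency has measure at most a power of $\epsilon$. Elsewhere the map is $C^2$, and its first two derivatives are $O(\cos^{-3}\varphi)$, where $\varphi$ is the next angle of incidence. By convexity, a rotation of the velocity by $O(\cos\varphi)$ makes the flight miss that scatterer. So the derivatives are bounded by a negative power of the distance to the singular set.

\begin{lemma}[Hopf]\label{hopf}
Let $A$ be an invariant measurable set. For $m\times m$-almost every $(p,q)\in U\times U$, if $W^s(p)$ meets $W^u(q)$, then $1_A(p)=1_A(q)$.
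\end{lemma}
\begin{proof}
Choose continuous functions which converge to $1_A$ in $L^2(\mu)$. Along a subsequence, their forward and backward Birkhoff averages converge to $1_A$ on a set $G\subset U'$ of full measure. Two points of $G$ on the same stable or unstable manifold therefore give $1_A$ the same value. By (3), $W^u(q)\setminus G$ is null in $W^u(q)$ for almost every $q\in G$. All intersections are transversal by \eqref{slopes}. So by (4), for almost every $p\in G$, any intersection point $z$ lies in $G$. Then $1_A(p)=1_A(z)=1_A(q)$.
\end{proof}

\begin{definition}
The {\em size} $r^s(p)$ of the stable leaf of $p=(y_p,\xi_p)\in U$ is the supremum of the radii $r$ for which there is a $C^1$ map $\phi:B(y_p,r)\to\R^n$ whose graph contains $p$ and is an open subset of $W^s(p)$. The size $r^u(p)$ is defined similarly.
\end{definition}

By \eqref{slopes} these maps are $\tau^{-1}$-Lipschitz. So for small $r$ their graphs stay away from $\partial U'$.

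\section{``Cutting lemma''- near-singular events and the size of leaves}\label{cuts}

\subsection{Near-singular events}
Choose $C_0$ so that $\rho_K(x+tv)\leq C_0t^2$ whenever $x\in\partial Q\cap K$, $v$ is a unit vector tangent to $K$ at $x$, and $|t|$ is small. Set $C_1:=C_0+2$. For small $\eta>0$ define two subsets of $M$:
\begin{enumerate}
\item $\mathcal{C}_\eta$ is the set of $(x,v)$ such that $x$ is within $C_1\eta$ of two different scatterers.
\item $\mathcal{T}_\eta$ is the set of $(x,v)$ such that $\rho_K(x)\leq C_1\eta$ and $|\langle\nabla\rho_K(x),v\rangle|\leq3C_1\sqrt\eta$, for some scatterer $K$ which is not bounded by hyperplanes.
\end{enumerate}
Since the scatterers meet transversally, $\mu(\mathcal{C}_\eta)\leq C\eta^2$. Also $\mu(\mathcal{T}_\eta)\leq C\eta^{3/2}$. Hence
\begin{equation}\label{weight}
w_\eta:=\eta^{-1}1_{\mathcal{C}_\eta}+3\eta^{-1/2}1_{\mathcal{T}_\eta}\qquad\text{satisfies}\qquad\int w_\eta\,d\mu\leq C\eta.
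\end{equation}

\begin{lemma}\label{detect}
Let $p$ have a regular future, and let $\gamma'$ be a trajectory with first singular time $t^*\geq2\sqrt\eta$. If $|\gamma_p-\gamma'|\leq\eta$ on $I:=[t^*-\sqrt\eta,t^*]$, then
$$\int_{t^*-2\sqrt\eta}^{t^*}w_\eta(g_tp)\,dt\geq1.$$
\end{lemma}
\begin{proof}
Suppose first that $\gamma_p$ is within $(C_0+1)\eta$ of two scatterers at some time in $I$. Then $g_tp\in\mathcal{C}_\eta$ during the preceding $\eta$ units of time, and we are done.

Suppose not. Then $\gamma'(t^*)$ is not a corner, so $\gamma'$ is tangent at time $t^*$ to a scatterer $K$. This $K$ is not bounded by hyperplanes, since otherwise the last flight would lie in $\partial K$. The tangent line stays within $C_0\eta$ of $K$ during $I$. If $\gamma'$ had a collision in $I$ before $t^*$, then at the last such collision $\gamma_p$ would be within $(C_0+1)\eta$ of two scatterers. So $\gamma'$ follows the tangent line throughout $I$. It follows that $\rho_K\circ\gamma_p\leq(C_0+1)\eta$ on $I$, and that $\gamma_p$ meets no other scatterer during $I$.

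The function $\rho_K\circ\gamma_p$ is convex along flights, and its derivative jumps upward at a collision with $K$. So it is convex on $I$, with values in $[0,C_1\eta]$. On the middle third of $I$ its derivative is therefore at most $3C_1\sqrt\eta$ in absolute value. There $g_tp\in\mathcal{T}_\eta$.
\end{proof}

\subsection{Short leaves are cut}

\begin{lemma}[Cutting lemma]\label{cutting}
There exist $C_2>0$ and $\theta\in(0,1)$ such that the following holds for all $\epsilon$ small enough, and almost every $p\in U$ with $r^s(p)<\epsilon$. There is a family of trajectories $(\gamma_s)_{0\leq s\leq1}$ with $\gamma_0=\gamma_p$, which cross $U'$ within distance $C_2\epsilon$ of $p$, such that:
\begin{enumerate}
\item For $s<1$, $\gamma_s$ has a regular future, and $J_s:=\partial_s\gamma_s$ belongs to $E^s$.
\item $|J_s(t)|\leq\eta_k:=C_2\theta^k\epsilon$ for all $s<1$, $k\geq0$ and $t\geq t_k$, where $t_k$ are the visit times of $p$.
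\item $\gamma_1$ has a first singular time $t^*<\infty$.
\end{enumerate}
The symmetric statement holds for $r^u$.
\end{lemma}
\begin{proof}
Let $r:=r^s(p)$, and let $\phi$ be the map on $B(y_p,r)$ whose graph lies in $W^s(p)$. It extends continuously to the closed ball. Given $a\in\R^n$ with $|a|=r$, let $\gamma_s$ be the trajectory of $p_s:=(y_p+sa,\phi(y_p+sa))$. Synchronizing the family shifts the time origins by $O(\epsilon)$. Item (1) holds by Theorem \ref{ks}.

\medskip
\textit{Part 1:} Item (2) holds for every $a$.

We have $|J_s(0)|\leq C\epsilon$, and $|J_s|$ does not increase. Integrating in $s$ gives $|\gamma_s(t)-\gamma_0(t)|\leq C\epsilon$ for all $t\geq0$. For $j\geq1$, both trajectories are straight on $[t_j-\tau,t_j+\tau]$. So their states at time $t_j$ are $C\epsilon$-close, and these states lie in a fixed compact subset of $\cO$. By Lemma \ref{window}, $|J_s(t_j)|\leq\theta_1|J_s(t_j-T_1)|$ whenever $t_j\geq T_1$. Visits are at least $2\tau$ apart. So the number of disjoint intervals $[t_j-T_1,t_j]$ in $[0,t_k]$ grows linearly in $k$, which gives (2).

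In the unstable case time runs backward, and these intervals lie just beyond the visits instead of just before them. This changes only $C_2$.

\medskip
\textit{Part 2:} If $p_1$ has a regular future, then $p_s$ converges to $p_1$ inside the manifold $W^s(p)$ as $s\to1$.

By the Poincar\'e recurrence theorem we may assume that there is $\ell>0$ such that $r^s(g_{t_k}p)>2\ell$ for infinitely many $k$. Choose such a $k$ with $\eta_k\ll\ell$. Follow each $\gamma_s$ to its crossing of $U'$ near time $t_k$. For $s<1$ these crossings form a path in $W^s(p)$ which starts at $g_{t_k}p$, and stays within $C\eta_k<\ell$ of it. So the path remains in a compact part of the graph through $g_{t_k}p$, and converges in $W^s(p)$. The transition map is a local diffeomorphism at $p_1$, and Theorem \ref{ks}(2) proves the claim.

\medskip
\textit{Part 3:} Item (3) holds for some $a$.

Otherwise, by Part 2 and \eqref{slopes}, the graph of $\phi$ extends inside $W^s(p)$ near every point of the sphere $|y-y_p|=r$. These local extensions agree on overlaps, because they are open subsets of the same manifold. So $\phi$ extends to a larger ball, contrary to the definition of $r$.
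\end{proof}

In this situation, integration in $s$ and continuity give
\begin{equation}\label{close}
|\gamma_1(t)-\gamma_0(t)|\leq\sup_{s<1}|J_s(t)|\qquad(0\leq t\leq t^*).
\end{equation}
In particular $\gamma_0(t^*)$ is close to $\partial Q$. So there is a $k$ with $t^*\in(t_k+\tau,t_{k+1}-\tau)$, which we call the {\em index of the cut}.

\begin{prop}[Summability of cuts]\label{summable}
$m\{r^s<\epsilon\}+m\{r^u<\epsilon\}\leq C\epsilon$ for all $\epsilon>0$.
\end{prop}
\begin{proof}
We may assume that $\epsilon$ is small. If the cut of $p$ has index $k$, then \eqref{close} and Lemma \ref{detect} give $p\in D_k(w_{\eta_k})$. By \eqref{kac} and \eqref{weight},
$$m\{r^s<\epsilon\}\leq\sum_{k\geq0}\int w_{\eta_k}\,d\mu\leq C\epsilon\sum_{k\geq0}\theta^k.$$
The unstable case is the same.
\end{proof}

\noindent\textbf{Remark:} The series is indexed by returns and not by time. No bound on the return times enters, and hence no rate of contraction.

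\subsection{The tail bound}
For a compact $\cW\subset\cO$, let $Z(\cW)$ be the set of states whose orbit does not meet $\cW$ during the time interval $[-1,0]$.

\begin{lemma}\label{ansatz}
Assume the Ansatz. For every $\kappa>0$ there is a compact $\cW\subset\cO$ such that
$$\limsup_{\eta\to0}\frac1\eta\int_{Z(\cW)}w_\eta\,d\mu\leq\kappa.$$
\end{lemma}
\begin{proof}
The measures $\eta^{-1}w_\eta\mu$ on $\overline{Q}\times S^{d-1}$ have bounded mass. Their weak limits are bounded by a constant times $\sigma:=\sigma_1+\sigma_2$. Here $\sigma_1$ is the volume on $\cS_1$, and $\sigma_2$ is the volume on $Y\times S^{d-1}$, where $Y$ is the set of points of $\partial Q$ which lie on exactly two scatterers.

\medskip
\textit{Claim:} $\sigma$-almost every $(x,v)$ has a neighborhood $V$ in $\overline{Q}\times S^{d-1}$, and a compact $\cW_V\subset\cO$, such that $\mu(V\cap Z(\cW_V))=0$.

\textit{Proof:} Let $(x,v)\in\cS_1$, and suppose that $(x,-v)$ satisfies the conclusion of the Ansatz. Then $(x-sv,v)\in\cO$ for a small $s>0$. Follow a nearby state backward for time $s$. It makes at most one collision, which is close to $x$ and almost tangential. So it arrives close to $(x-sv,v)$.

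Now let $x\in Y$. Let $N$ bound the number of collisions near $x$. Let $v_1,v_2,\ldots$ be the finitely many images of $v$ under words of length at most $N$ in the reflections in the two tangent planes at $x$. Reflections preserve the measure on the sphere. So for $\sigma_2$-almost every $(x,v)$, no $v_j$ is tangent to either plane, and every $(x,-v_j)$ which points into $Q$ satisfies the conclusion of the Ansatz.

Follow a nearby state backward. If its velocity is close to a $v_j$ for which $-v_j$ does not point into $Q$, then it collides within a time comparable to its distance from $x$. After that its velocity is close to another $v_j$. So after at most $N$ collisions it is still close to $x$, with velocity close to a $v_j$ for which $-v_j$ points into $Q$. It then passes close to $(x-sv_j,v_j)\in\cO$. The claim follows.

\medskip
Finitely many open sets $V$ as in the claim cover all but an arbitrarily small $\sigma$-measure. The complement of their union is closed, so its measure is upper semi-continuous under weak limits. Let $\cW$ be the union of the corresponding sets $\cW_V$.
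\end{proof}

\begin{prop}[Tail bound]\label{tail}
Let $E\subset U$ be a compact set of points with regular futures, and let $E_\epsilon$ be its $\epsilon$-neighborhood. Assume that either
\begin{enumerate}
\item[(a)] the future of every point of $E$ is contracting, or
\item[(b)] the Ansatz holds.
\end{enumerate}
Then $m(E_\epsilon\cap\{r^s<\epsilon\})=o(\epsilon)$. The symmetric statement holds for $r^u$.
\end{prop}
\begin{proof}
Fix $\kappa\in(0,1)$. For $p\in E_\epsilon\cap\{r^s<\epsilon\}$, let $\gamma_s$ and $t^*$ be given by Lemma \ref{cutting}, and let $k$ be the index of the cut. Regularity on a bounded time interval is an open condition, and $\gamma_1$ starts within $C\epsilon$ of $E$. So for any given $T$, we have $t^*>T+2$ once $\epsilon$ is small enough.

\medskip
\textit{Case (a):} By compactness and the continuity of $E^s$, there are $T$ and a neighborhood of $E$ in which every field in $E^s$ satisfies $|J(t)|\leq\kappa|J(0)|$ for $t\geq T$. So Lemma \ref{detect} applies with $\eta=C\epsilon\min\{\kappa,\theta^k\}$. The measure in question is at most $C\epsilon\sum_k\min\{\kappa,\theta^k\}$, and this sum tends to $0$ with $\kappa$.

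\medskip
\textit{Case (b):} Choose $k_0$ with $\theta^{k_0}\leq\kappa$. As in Proposition \ref{summable}, the points with $k\geq k_0$ have measure at most $C\kappa\epsilon$. Let $\cW$ be given by Lemma \ref{ansatz} for $\kappa/k_0$. Let $\cW'\subset\cO$ be a compact neighborhood of $\cW$, with constants $T_1,\theta_1$ from Lemma \ref{window}. We choose $T$ below.

Suppose that $k<k_0$, and set $\eta:=C_2\epsilon$. If $g_tp\in Z(\cW)$ for all $t\in[t^*-2\sqrt\eta,t^*]$, then $p\in D_k(w_\eta1_{Z(\cW)})$ by Lemma \ref{detect}. By \eqref{kac}, these points have total measure at most $C\kappa\epsilon$.

Otherwise $g_{t'}p\in\cW$ for some $t'\in[t^*-2,t^*]$. The positions of the states in $\cW$ are at a positive distance from $\partial Q$. So $t^*-t'$ is bounded below, and for small $\epsilon$ the states of all the $\gamma_s$ at time $t'$ lie in $\cW'$. Hence $|J_s(t')|\leq\theta_1|J_s(t'-T_1)|$. By convexity, the slope of $|J_s|$ on $[0,t'-T_1]$ is at most $-\frac{1-\theta_1}{T_1}|J_s(t')|$. Since $t'>T$,
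$$|J_s(t')|\leq\frac{T_1}{(1-\theta_1)(T-T_1)}|J_s(0)|\leq\frac{\kappa\epsilon}{k_0},$$
provided that $T$ was chosen large enough. By \eqref{close} and Lemma \ref{detect}, $p\in D_k(w_{\kappa\epsilon/k_0})$. These points also have total measure at most $C\kappa\epsilon$.

The Ansatz is invariant under time reversal, so the same proof works for $r^u$.
\end{proof}

\section{Invariant sets have finite perimeter}\label{bv}

Let $A$ be an invariant measurable set. Its trace on $U$ is well defined up to an $m$-null set.

\begin{prop}\label{finite}
$A\cap U$ has finite perimeter in $U$.
\end{prop}
\begin{proof}
Divide $U$ into congruent cubes of a small side $\epsilon$. Call two cubes {\em neighbors} if they are equal or share a face. By \eqref{slopes} and Lemma \ref{meet}, there is a constant $R$ with the following property: if $p$ and $q$ lie in neighboring cubes, $r^s(p)\geq R\epsilon$ and $r^u(q)\geq R\epsilon$, then $W^s(p)$ meets $W^u(q)$.

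By Proposition \ref{summable} there is a measurable $P_\epsilon\subset U$ on which $r^s,r^u\geq R\epsilon$, with $m(U\setminus P_\epsilon)\leq C\epsilon$. Call a cube {\em good} if it meets $P_\epsilon$ in positive measure, and {\em bad} otherwise. By Lemma \ref{hopf}, $1_A$ is almost everywhere constant on the intersection of $P_\epsilon$ with the union of any two good neighbors.

Define $u_\epsilon$ to be this constant on each good cube, and $0$ on the bad cubes. Then $u_\epsilon=1_A$ almost everywhere on $P_\epsilon$, so $u_\epsilon\to1_A$ in $L^1(U)$. The function $u_\epsilon$ jumps only across faces of bad cubes. There are at most $C\epsilon^{1-2n}$ bad cubes, and each face has area $\epsilon^{2n-1}$. So the total variations of the $u_\epsilon$ are bounded. The total variation is lower semi-continuous under $L^1$ convergence, and the proposition follows.
\end{proof}

We recall De Giorgi's theorem \cite[Theorem~3.59]{AFP}. The reduced boundary $\partial^*A\subset U$ of a set of finite perimeter is countably $(2n-1)$-rectifiable, and the perimeter equals $\cH^{2n-1}(\partial^*A)$. At each $p\in\partial^*A$, the rescaled sets $(A-p)/\epsilon$ converge in $L^1_{\mathrm{loc}}$ to a half-space. Its boundary $H_p$ is the approximate tangent plane of $\partial^*A$ for $\cH^{2n-1}$-almost every $p$. If the perimeter vanishes, then $1_A$ is almost everywhere constant on $U$.

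\medskip
\noindent\textbf{Summary up to here}
\begin{itemize}
\item The leaves shorter than $\epsilon$ have measure $O(\epsilon)$ in all of $U$ (Proposition \ref{summable}).
\item Near a compact set of points with regular futures, the stable ones have measure $o(\epsilon)$, if those futures are contracting or the Ansatz holds (Proposition \ref{tail}).
\item An invariant set has a rectifiable boundary of finite area (Proposition \ref{finite}).
\end{itemize}

\section{The boundary of an invariant set}\label{boundary}

\subsection{The normal chooses a time direction}
For a hyperplane $H$ in the tangent space of the section, let $I_H$ be a Jacobi field which spans its symplectic complement. The sign of $\langle I_H(0),I_H'(0)\rangle$ depends only on $H$, and we call it the {\em sign of $H$}.

\begin{lemma}\label{sheets}
Up to an $\cH^{2n-1}$-null set, the points of $U$ whose future is not regular are covered by countably many $C^1$ hypersurfaces whose tangent planes have negative sign. The same holds for the points whose past is not regular, with positive sign.
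\end{lemma}
\begin{proof}
Let $(x,v)$ be the state of such a point at its first singular time. It belongs to a $C^1$ manifold $\cM$ of dimension $2n-1$: either the unit tangent bundle of the boundary of a scatterer, or the product of $S^{d-1}$ with a transversal intersection of two such boundaries.

Define a map $\Phi$ near $(x,v)$ in $\cM$ as follows. Go back along the straight line for a short rational time, and then follow the billiard flow backward to the section. This map is $C^1$, and the images of countably many maps of this kind cover the set in question. By the area formula, their critical values are $\cH^{2n-1}$-null. The rest of each image is a countable union of $C^1$ hypersurfaces.

Consider a regular point $(x,v)$ of $\Phi$, reached at time $t>0$ from the section. There is a vector $\nu\neq0$, orthogonal to $v$, which is orthogonal to the position component of every tangent vector of $\cM$ at $(x,v)$. For a tangency, $\nu$ is the normal of the scatterer. For a corner, $\nu$ is a vector in the span of the two normals. So every Jacobi field $J$ in the image of $d\Phi$ satisfies $\langle J(t),\nu\rangle=0$. This reads $\omega(J,I)=0$, where $I(t)=0$ and $I'(t)=\nu$. The function $|I|$ is convex, vanishes at $t$, and is positive before $t$. Hence $\langle I(0),I'(0)\rangle<0$. Time reversal gives the second statement.
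\end{proof}

\begin{lemma}\label{direction}
At $\cH^{2n-1}$-almost every $p\in\partial^*A$, at least one of the following holds:
\begin{enumerate}
\item[(s)] the future of $p$ is regular, and $E^s(p)\not\subset H_p$;
\item[(u)] the past of $p$ is regular, and $E^u(p)\not\subset H_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two rectifiable sets have the same tangent planes at almost every point of their intersection. So by Lemma \ref{sheets}, almost every $p$ for which $H_p$ has positive sign has a regular future, and almost every other $p$ has a regular past. A Lagrangian subspace is contained in $H_p$ if and only if it contains $I_{H_p}$. By \eqref{slopes}, $\langle I(0),I'(0)\rangle\leq0$ for $I\in E^s$, and $\langle I(0),I'(0)\rangle>0$ for non-zero $I\in E^u$. So (s) holds in the first case, and (u) in the second.
\end{proof}

\subsection{Leaves which cross the boundary are cut}
We have no bound on the Jacobians of the holonomies. The next proof avoids them by working in thin tubes, in which a single short unstable leaf meets all the long stable leaves.

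\begin{prop}\label{crossing}
Let $F\subset\partial^*A$ be a Borel set with $\cH^{2n-1}(F)>0$ on which (s) holds. Then there is a compact $E\subset F$ such that
$$\liminf_{\epsilon\to0}\frac1\epsilon\,m(E_\epsilon\cap\{r^s<\epsilon\})>0.$$
The symmetric statement holds for (u) and $r^u$.
\end{prop}
\begin{proof}
By the theorems of Lusin and Egorov, there is a compact $E\subset F$ with $\cH^{2n-1}(E)>0$ on which $H_p$ is continuous, and on which the convergence of $(A-p)/\epsilon$ to a half-space is uniform.

\medskip
\textit{Step 1: Tubes.} For $p\in E$ and $\epsilon>0$, introduce coordinates $(a,b)\in\R^n\times\R^n$ by
$$(a,b)\mapsto p+\epsilon\,(a,\,S^s(p)a+b).$$
In these coordinates $E^s(p)=\{b=0\}$, and $H_p=\{\langle\alpha_p,a\rangle+\langle\beta_p,b\rangle=0\}$. By (s) and compactness, we may normalize so that $|\alpha_p|=1$ and $|\beta_p|\leq C$. So there is $h>0$, independent of $p$, such that for every $b\in[-h,h]^n$, each side of $H_p$ contains at least a third of the ball $\{|a|<1\}\times\{b\}$.

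Let $V_p:=\{|a|<1\}\times[-h,h]^n$. It has measure $c\epsilon^{2n}$, and lies within distance $L\epsilon$ of $p$, for a constant $L\geq4$. Divide $[-h,h]^n$ into cubes of a small side $\delta$, to be chosen later. This divides $V_p$ into {\em tubes}. The following two facts hold for all $\epsilon$ small enough with respect to $\delta$, uniformly in $p\in E$:
\begin{enumerate}
\item At least a quarter of each tube lies in $A$, and at least a quarter lies outside $A$.
\item $\|S^s(z)-S^s(p)\|\leq\delta$ at every point $z$ with a regular future in the coordinate region $\{|a|\leq2,\,|b|\leq h\sqrt{n}+6/\tau\}$.
\end{enumerate}
The first follows from the uniform convergence to a half-space, and the second from the continuity of $E^s$.

\medskip
\textit{Step 2:} There is a constant $R$ such that, for small $\delta$ and in each tube, either $\{r^u<R\delta\epsilon\}$ has full measure, or $\{r^s<4\epsilon\}$ has at least a quarter of the measure.

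Let $p'$ and $q$ lie in the same tube, with $r^s(p')\geq4\epsilon$ and $r^u(q)\geq R\delta\epsilon$. The stable graph through $p'$ is defined over $\{|a|\leq2\}$. By (2), its $b$-coordinate varies there by at most $3\delta$. So over the point $y_q$, this graph passes within $C\delta\epsilon$ of $q$. Apply Lemma \ref{meet} on the ball $\overline{B}(y_q,R\delta\epsilon/2)$. If $R$ is a large constant and $R\delta<1$, it shows that $W^s(p')$ meets $W^u(q)$.

If the first alternative fails, then the tube contains a set of positive measure of such points $q$. By Lemma \ref{hopf}, $1_A$ is then almost everywhere constant on the part of the tube where $r^s\geq4\epsilon$. By (1), that part misses at least a quarter of the tube.

\medskip
\textit{Step 3: Summation.} Adding up over the tubes of $V_p$,
$$m(V_p\cap\{r^u<R\delta\epsilon\})+4\,m(V_p\cap\{r^s<4\epsilon\})\geq m(V_p)=c\epsilon^{2n}.$$
Let $p$ run over a maximal $3L\epsilon$-separated subset of $E$. The sets $V_p$ are then disjoint. Since $\cH^{2n-1}(E)>0$, there are at least $c\epsilon^{1-2n}$ of them for small $\epsilon$. By Proposition \ref{summable},
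$$CR\delta\epsilon+4\,m(E_{L\epsilon}\cap\{r^s<L\epsilon\})\geq c\epsilon.$$
The constants do not depend on $\delta$. Choose $\delta$ so that $CR\delta\leq c/2$, and the proposition follows.

For (u), exchange the roles of the stable and unstable objects. Lemma \ref{meet}, Lemma \ref{hopf} and Proposition \ref{summable} are symmetric in them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perimeter}]
The first assertion is Proposition \ref{finite}. Let $F$ be the set of points of $\partial^*A$ which satisfy (s) and have a contracting future. If $\cH^{2n-1}(F)>0$, then Proposition \ref{crossing} contradicts Proposition \ref{tail}(a). So $F$ is null, and the same holds for (u) and contracting pasts. Now apply Lemma \ref{direction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Under the Ansatz, Proposition \ref{crossing} and Proposition \ref{tail}(b) show that the points of $\partial^*A$ which satisfy (s) or (u) form an $\cH^{2n-1}$-null set. By Lemma \ref{direction}, $\cH^{2n-1}(\partial^*A)=0$. So $1_A$ is almost everywhere constant on $U$. The section $U$ does not depend on $A$. Hence the flow box $\{g_tp:p\in U,\,|t|<\tau\}$ lies, modulo a null set, in one ergodic component.
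\end{proof}

\section{Proof of Theorem \ref{main}}\label{global}

In this section we assume that almost every point of $\partial Q$ is dispersing. The dispersing points then form an open and dense subset of $\partial Q$.

\begin{lemma}\label{rays}
Let $\cM$ be $\cS_1$, or $\cS_2$, or the set of unit vectors which point strictly into $Q$ from a fixed point of $\overline{Q}$. For almost every $(x,v)\in\cM$, the ray $x+tv$ lies in $Q$ for small $t>0$, and its first subsequent meeting with $\partial Q$ exists, is transversal, and takes place at a dispersing point. In particular, the Ansatz holds.
\end{lemma}
\begin{proof}
In the case of $\cS_1$, discard the null set where $x$ is not dispersing. In all cases the ray then enters $Q$.

The map $(x,v)\mapsto v$ on $\cM$, and the map $(x,v,t)\mapsto x+tv$ on $\cM\times(0,\infty)$, are submersions. This is clear when $v$ ranges over an open subset of the sphere. For $\cS_1$ it holds because moving $x$ in the direction $v$ changes $v$ by a non-zero multiple of the normal. So for almost every $(x,v)$ the ray is dense in $\mathbb{T}^d$, and it returns to $\partial Q$.

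For a scatterer $K$, the set $\mathcal{N}:=\{(x,v,t):x+tv\in\partial K\}$ is a $C^1$ manifold of the same dimension as $\cM$, and it maps submersively to $\partial K$. Therefore the preimage of the non-dispersing points of $\partial Q\cap\partial K$ is null in $\mathcal{N}$, and its projection to $\cM$ is null. The tangential meetings are the critical points of the projection $\mathcal{N}\to\cM$, so their image is null as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ be an invariant measurable set.

\medskip
\textit{Step 1:} There is a locally constant function $\chi$ on the dispersing points such that $1_A=\chi(y)$ on almost every trajectory which collides at $y$.

Let $y$ be dispersing, and let $v$ point strictly into $Q$. For small $s>0$, the state $(y+sv,v)$ belongs to $\cO$. By Theorem \ref{local}, $1_A$ is almost everywhere constant near it. So on the space of outgoing states over dispersing points, $1_A$ agrees almost everywhere with a locally constant function. The open hemisphere of outgoing velocities is connected, so this function depends only on $y$.

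It follows that $\chi(y)=\chi(y')$ whenever $y$ and $y'$ are joined by a flight which is transversal at both ends, since the nearby flights have positive measure.

\medskip
\textit{Step 2:} $\chi$ extends to a locally constant function on $\partial Q$.

Let $y\in\partial Q$ be arbitrary. The normals at $y$ are independent, so a non-empty open set of directions points strictly into $Q$. By Lemma \ref{rays}, one of them leads transversally to a dispersing point $y'$. Every dispersing point $y''$ close to $y$ is then joined to $y'$ by a flight which is transversal at both ends. So $\chi(y'')=\chi(y')$, and $\chi$ is constant near $y$.

\medskip
\textit{Step 3:} $\chi$ is constant.

Otherwise $\partial Q$ is the disjoint union of the non-empty compact sets $\chi^{-1}(0)$ and $\chi^{-1}(1)$. Take a shortest path in $\overline{Q}$ between them, with endpoints $y_0$ and $y_1$. By minimality its interior lies in $Q$, so it is a straight segment. Again by minimality, if $x$ is a point of the segment close to $y_0$, then the open ball around $x$ of radius $|x-y_0|$ lies in $Q$. So the segment is perpendicular to every scatterer through $y_0$, and the same holds at $y_1$.

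Fix an interior point of the segment, and rotate the segment slightly about it. We obtain transversal flights with one end near $y_0$ and the other near $y_1$. By Lemma \ref{rays}, both ends of almost every such flight are dispersing. This contradicts Step 1.

\medskip
By Lemma \ref{rays}, almost every trajectory collides at a dispersing point. So $1_A$ is constant almost everywhere.
\end{proof}

\section{Examples and discussion}

Theorem \ref{main} applies in every dimension to the following systems.
\begin{enumerate}
\item The Lorentz gas on the torus with arbitrary $C^3$ scatterers of positive curvature. They may be disjoint or may overlap transversally, and the horizon may be finite or infinite.
\item Bounded tables whose walls are pieces of such scatterers. Place the table in a large torus.
\item Tables with flat points, such as the complement of $\{\sum_i|x_i|^p\leq r^p\}$ in $\R^d/\mathbb{Z}^d$, for real $p\geq4$ and $r<\frac12$. Planar tables of this kind were studied in \cite{CZ}. The periodic orbits along the coordinate axes carry constant Jacobi fields. They have $0$ Lyapunov exponents and are not summable, and the system is not uniformly hyperbolic.
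\end{enumerate}

We close with the limits of the argument.
\begin{enumerate}
\item The Ansatz remains a hypothesis of Theorem \ref{local}. For planar tables it was removed in \cite{CS}. Theorem \ref{perimeter} shows what would be needed in general: a rectifiable hypersurface of non-contracting orbits must be excluded as a boundary between ergodic components. We do not do this, and in particular we do not prove the ergodicity of hard balls in a box.
\item The proof gives no rate of mixing. It avoids the complexity of the singularities by using only the invariant measure, and so it says nothing about the growth of an individual leaf.
\item Proposition \ref{finite} uses only the transversality \eqref{slopes}, Lemma \ref{hopf}, and the bound $m\{r^s<\epsilon\}+m\{r^u<\epsilon\}=O(\epsilon)$. Its proof therefore applies to any volume preserving map with these three properties on an open set. The bound follows from the integrability of $1/r^s$ and $1/r^u$. It would be interesting to know when it holds for the weak leaves of \cite{BO}.
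\end{enumerate}

\end{document}
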